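\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\BB}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title[Truncations of eigenfunction expansions]{$L^p$ convergent truncations of eigenfunction expansions on spheres, balls, and general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard spherical harmonics on $\Sp^d$ can be ordered to form a Schauder basis of $L^p$ if and only if $2d/(d+1)<p<2d/(d-1)$. For the Dirichlet Laplacian on a ball, the same condition characterizes the existence of an $L^p$ convergent sequence of finite partial sums. We also construct a bounded planar domain on which no such sequence exists for any $p\neq2$.
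\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec1}
We consider the eigenvalue problem
\begin{equation}\label{eig}
 -\Delta e=\lambda e\quad\text{in }X,
\end{equation}
where $d\ge2$ and $X$ is either the unit sphere $\Sp^d$ or a bounded domain in $\RR^d$. In the second case we require $e=0$ on $\partial X$. Given an orthonormal basis $\cB$ of solutions to \eqref{eig} and a finite set $E\subset\cB$, let
\[
 T_Ef=\sum_{e\in E}(f,e)\,e .
\]
Spectral Galerkin schemes are built on these projections, whose $L^p$ norms depend strongly on the shape of $E$. On the torus, balls of frequencies give divergent expansions for all $p\ne2$ by Fefferman's theorem~\cite{F}, while cubes give convergent ones for $1<p<\infty$. Kukavica and Xu~\cite{KX} used the cubes to carry out a Galerkin construction for the stochastic Navier--Stokes equations in $L^p$. Fefferman, Hajduk, and Robinson~\cite{FHR} raised the question of whether other domains also admit finite sets $E_k$ such that $T_{E_k}f\to f$ for every $f\in L^p$. To our knowledge, the question has remained open even for the disc; cf.~\cite{A2}.

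In this paper, we answer this question. On the unit ball $\BB^d$, such sets exist precisely when
\begin{equation}\label{range}
 \frac{2d}{d+1}<p<\frac{2d}{d-1}.
\end{equation}
On $\Sp^d$ we prove more: in the range \eqref{range}, the standard spherical harmonics are a Schauder basis of $L^p$ when listed in an explicit order. For the harmonics $Y_l^m$ on $\Sp^2$, this is essentially the order of increasing $2^{|m|}(l+1)$. In the opposite direction, we construct a bounded planar domain on which every choice of $\cB$ and $E_k$ fails for every $p\neq2$.

The idea which we take from \cite{KX} is to keep the projections orthogonal and sharp, and to change the shape of the cut-off until it can be estimated by one-dimensional partial sums acting on $L^p(l^2)$. The $l^2$-valued bound in \cite[Lemma~2.2]{KX} is the first step of our induction on the dimension. We do not use rectangles in the radial and angular indices, since near a pole their radial side resembles the ball multiplier. Instead, we cut each angular mode at its own eigenvalue, and we let these eigenvalues form a lacunary sequence. On a dyadic spectral block, the resulting projection is an angular partial sum plus at most three radial partial sums. Littlewood--Paley theory then reduces the problem to $l^2$-valued bounds for the two kinds of sums. The negative results rest on infinite chains of eigenfunctions with the property that a projection of moderate norm which keeps one link has to keep the next.

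The study of mean convergence for these expansions goes back to Pollard~\cite{P}, Wing~\cite{Wi}, and Newman and Rudin~\cite{NR}. Their work identifies \eqref{range} as the range for zonal and radial functions summed in the natural order. For general functions, summation by eigenvalue fails for all $p\neq2$; cf.~\cite{BoC} for spheres and \cite{KST} for general elliptic operators. C\'ordoba~\cite{C} and Mockenhaupt~\cite{M} bounded the ball multiplier on $L^p_{\rm rad}L^2_{\rm ang}$ in the range \eqref{range}. Balodis and C\'ordoba~\cite{BC} proved the convergence of Fourier--Bessel series on $\BB^d$ in the same mixed norm, and Ciaurri has studied analogous uniform bounds for Jacobi series. The closest result in the $L^p$ norm is due to Acosta Babb~\cite{A2}, who obtained convergence on the disc for $2\le p<4$ and $f$ in a proper subspace of $L^p$. The positive results for all of $L^p$ that we know of concern tori and domains derived from them by reflection; cf.~\cite{A1}.

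Several of our tools are borrowed. Lemma~\ref{L02} adapts the weighted argument of \cite{C,M}. Lemma~\ref{L04} uses the mechanism behind the Marcinkiewicz multiplier theorem and the lacunary polygons of \cite{CF}. The splitting of the kernel in Lemma~\ref{L06} goes back to \cite{P}, and the contour integral in Lemma~\ref{L07} is classical \cite[Chapter~18]{W}. The tuning of spectra by means of small openings is in the spirit of \cite{CV}.

Section~\ref{sec2} fixes the notation and collects square function estimates, and Section~\ref{sec3} contains the statements. Convergent truncations are constructed in Section~\ref{sec4}, and the negative results are proven in Section~\ref{sec5}.

\section{Notation and preliminaries}\label{sec2}
\subsection{Basic notation}
Throughout, $1<p<\infty$. The letter $C$ stands for constants that depend at most on $d$ and $p$, unless a subscript indicates otherwise. An \emph{eigenbasis} is an orthonormal basis of $L^2(X)$ consisting of solutions to \eqref{eig}.

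\begin{definition}[Truncation]
An \emph{$L^p$ truncation} of an eigenbasis $\cB$ is a sequence of finite sets $E_k\subset\cB$ such that $T_{E_k}f\to f$ in $L^p(X)$ for all $f\in L^p(X)$.
\end{definition}

Eigenfunctions are bounded. They span a dense subspace of $L^p$, because if $g\in L^{p'}$ annihilates them, then $e^{t\Delta}g\in L^2$ vanishes for all $t>0$. Hence $(E_k)$ is an $L^p$ truncation if and only if
\begin{equation}\label{crit}
 \sup_k\Vert T_{E_k}\Vert_{L^p\to L^p}<\infty
 \quad\text{and every $e\in\cB$ belongs to $E_k$ for all large $k$.}
\end{equation}
By duality and interpolation, an $L^p$ truncation is an $L^q$ truncation whenever $|1/q-1/2|\le|1/p-1/2|$.

We write the points of $\Sp^d$ as $(\theta\sin r,\cos r)$ and those of $\BB^d$ as $r\theta$, where $\theta\in\Sp^{d-1}$. Set
\begin{align*}
 &x=\cos r, && \cI=(-1,1), && m(x)=(1-x^2)^{(d-2)/2} &&\text{for }\Sp^d,\\
 &x=r^2, && \cI=(0,1), && m(x)=\tfrac12x^{(d-2)/2} &&\text{for }\BB^d.
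\end{align*}
The volume element is $d\sigma\,d\theta$, where $d\sigma=m\,dx$. For $\nu\in\frac12\mathbb N_0$, define an orthonormal basis of $L^2(\cI,dx)$ by
\[
 y_{\nu,n}=(1-x^2)^{\nu/2}q_{\nu,n}(x),\ n\ge0,
 \qquad\text{or}\qquad
 y_{\nu,n}=\frac{J_\nu(z_{\nu,n}r)}{|J_\nu'(z_{\nu,n})|},\ n\geq1,
\]
for the sphere and the ball, respectively. Here $q_{\nu,n}$ are the orthonormal polynomials for the weight $(1-x^2)^\nu$, and $z_{\nu,n}$ are the positive zeros of the Bessel function $J_\nu$.

Let $(Y_j)_{j\ge1}$ be an orthonormal basis of spherical harmonics on $\Sp^{d-1}$, with degrees $l_j$, and let $\nu_j=l_j+(d-2)/2$. Then the functions
\begin{equation}\label{sep}
 e_{j,n}=m(x)^{-1/2}y_{\nu_j,n}(x)\,Y_j(\theta)
\end{equation}
form an eigenbasis. We denote by $\mu_{j,n}\ge1$ the corresponding eigenvalue of $1-\Delta$, which is strictly increasing in $n$. Let $P_j$ be the projection onto $Y_j$ in the variable $\theta$, and let $\Pi_M=\sum_{j\le M}P_j$. The radial partial sums are
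\[
 \cR_{\nu,N}F=m^{-1/2}K_{\nu,N}(m^{1/2}F),
\]
where $K_{\nu,N}$ is the operator on $L^2(\cI,dx)$ with the kernel $\sum_{n\le N}y_{\nu,n}(x)y_{\nu,n}(x')$. An empty sum is zero.

\subsection{Preliminaries on square function estimates}
A family of operators is \emph{$l^2$-bounded} on $L^p$ if
\[
 \Bigl\Vert\Bigl(\sum_i|A_if_i|^2\Bigr)^{1/2}\Bigr\Vert_p\le C\Bigl\Vert\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\Vert_p
\]
for all finite choices of its members $A_i$ and of functions $f_i$. This property is preserved by sums, products, finite unions, and bounded scalar multiples, and it passes to the adjoints on $L^{p'}$. By the Marcinkiewicz--Zygmund theorem, a single bounded operator is $l^2$-bounded, and hence so is a sequence of operators with summable norms. The same holds for integral operators whose kernels are dominated by the kernel of one bounded positive operator.

\begin{Lemma}\label{L01}
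List the trigonometric system on $\Sp^1$ as $1,\cos\theta,\sin\theta,\cos2\theta,\ldots$, and normalize it. Its partial sum projections are $l^2$-bounded on $L^p(\Sp^1)$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L01}]
We argue as in \cite[Lemma~2.2]{KX}. The projection onto the nonnegative frequencies is bounded on $L^p(l^2)$. The projection onto the frequencies $|k|\le n$ is the difference of two of its conjugates by modulations, and modulating the components does not change a square function. Each remaining partial sum differs from one of these by an operator with kernel bounded by $1/\pi$.
\end{proof}

Let $\cH g(x)=\mathrm{p.v.}\int_{\cI}g(x')(x-x')^{-1}dx'$. Recall that $\cH$ is bounded on $L^2(\cI,w\,dx)$ if $w$ is a Muckenhoupt $A_2$ weight on $\cI$, with a bound depending only on the $A_2$ constant. Also, the quotient of two $A_1$ weights belongs to $A_2$; cf.~\cite[Chapter~7]{D}.

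\begin{Lemma}\label{L02}
Assume \eqref{range}. Consider all the operators $AF=m^{-1/2}a\,\cH(b\,m^{1/2}F)$ such that, for one choice of the signs,
\[
 |a|^2\le\omega^{\mp1},\qquad |b|^2\le\omega^{\pm1},\qquad
 \omega(x)=\bigl(\alpha\operatorname{dist}(x,Z)+\gamma\bigr)^{1/2},
\]
where $\alpha,\gamma>0$ and $Z\subset\RR$ consists of one or two points. This family is $l^2$-bounded on $L^p(\sigma)$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L02}]
The family is closed under adjoints, so by duality and interpolation we may assume that $p>2$. Then $q=(p/2)'>d$. Fix $s$ and $u$ with $d<s<q$ and $2<u<2s/d$. Let $M_\sigma$ be the maximal operator over subintervals of $\cI$ relative to $\sigma$, and let $C_0$ be its norm on $L^{q/s}(\sigma)$. Given $v\ge0$ with $\Vert v\Vert_{L^q(\sigma)}=1$, we use Rubio de Francia's iteration to define
\[
 w^s=\sum_{k\ge0}(2C_0)^{-k}M_\sigma^k(v^s).
\]
Then $v\le w$, $\Vert w\Vert_{L^q(\sigma)}\le2$, and $M_\sigma(w^s)\le2C_0w^s$.

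Denote by $\langle\cdot\rangle_I$ the Lebesgue average over an interval $I\subset\cI$. Since $(d-2)/2<s/u-1$, we have $m\in A_{s/u}$. Therefore,
\[
 \langle w^u\rangle_I
 \le\langle w^sm\rangle_I^{u/s}\langle m^{-u/(s-u)}\rangle_I^{1-u/s}
 \le C\langle m\rangle_I^{u/s}\langle m^{-u/(s-u)}\rangle_I^{1-u/s}\operatorname*{ess\,inf}_Iw^u
 \le C\operatorname*{ess\,inf}_Iw^u,
\]
that is, $w^u\in A_1$. Since $u'<2$, also $\omega^{-u'}\in A_1$, uniformly in $\alpha$, $\gamma$, and $Z$. By H\"older's inequality, $w$, $\omega^{-1}$, and $w\omega^{-1}$ belong to $A_1$. Hence $w\omega^{\pm1}\in A_2$ with uniform constants, and
\[
 \int|AF|^2v\,d\sigma\le\int|\cH(bm^{1/2}F)|^2w\omega^{\mp1}dx
 \le C\int|F|^2w\,d\sigma .
\]
We apply this to each pair $(A_i,F_i)$, sum in $i$, use H\"older's inequality, and take the supremum over $v$.
\end{proof}

\section{Assumptions and main results}\label{sec3}
The \emph{standard basis} of $\Sp^d$ and its order are defined recursively. On $\Sp^1$ we take the system in Lemma~\ref{L01}. If $(Y_j)$ is the ordered standard basis of $\Sp^{d-1}$, then the standard basis of $\Sp^d$ is \eqref{sep}, and we list it
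\begin{equation}\label{order}
 \text{in the order of increasing }2^j\mu_{j,n},
\end{equation}
breaking ties arbitrarily. On $\BB^d$, the standard basis is \eqref{sep} with the same $(Y_j)$.

\begin{Theorem}[Spheres]\label{T01}
Let $d\geq2$. If \eqref{range} holds, then the standard basis of $\Sp^d$ in the order \eqref{order} is a Schauder basis of $L^p(\Sp^d)$, and its partial sum projections are $l^2$-bounded. If \eqref{range} fails, then the standard basis has no $L^p$ truncation. In particular, it is then not a Schauder basis in any order.
\end{Theorem}

\begin{Theorem}[Balls]\label{T02}
Let $d\geq2$. There is an increasing sequence of finite subsets of the standard basis of $\BB^d$ which is an $L^p$ truncation for every $p$ satisfying \eqref{range}. If \eqref{range} fails, then no eigenbasis of $\BB^d$ has an $L^p$ truncation.
\end{Theorem}

Thus, for each $p\neq2$, a ball of sufficiently large dimension is a smooth domain without an $L^p$ truncation. If the boundary is allowed to be irregular, a single planar domain excludes all these exponents.

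\begin{Theorem}[General domains]\label{T03}
There exists a bounded connected open set $\Omega\subset\RR^2$ such that no eigenbasis of $\Omega$ has an $L^p$ truncation for any $p\ne2$.
\end{Theorem}

We do not determine whether a nonstandard eigenbasis of $\Sp^d$ can have a larger range, whether the eigenfunctions of $\BB^d$ can be added one at a time, or whether $\Omega$ can be chosen smooth.

We shall use the following form of the Littlewood--Paley inequality. Since the heat kernels of $\Sp^d$ and $\BB^d$ obey Gaussian upper bounds, it follows from the spectral multiplier theorem \cite[Theorem~3.1]{DOS} by Khintchine's inequality and duality.

\begin{Lemma}\label{L03}
Let $X$ be $\Sp^d$ or $\BB^d$. Let $\varphi\in C_0^\infty((1/2,2))$ be real with $\sum_{k\in\mathbb Z}\varphi(2^{-k}t)^2=1$ for $t>0$, and set $\varphi_k=\varphi(2^{-k}(1-\Delta))$. Then
\[
 \frac1C\Bigl\Vert\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\Vert_p
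 \le\Bigl\Vert\Bigl(\sum_{i,k}|\varphi_kf_i|^2\Bigr)^{1/2}\Bigr\Vert_p
 \le C\Bigl\Vert\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\Vert_p .
\]
\end{Lemma}

\section{Existence of convergent truncations}\label{sec4}
Let $X$ be $\Sp^d$ or $\BB^d$. We call $E=\{e_{j,n}:j\le M,\ n\le N_j\}$ a \emph{lacunary set} if there exist $\lambda_1,\ldots,\lambda_M>0$ with $\lambda_{j+1}\le\lambda_j/2$ such that
\[
 \mu_{j,n}\le\lambda_j\ \text{ for }n\le N_j,\qquad
 \mu_{j,n}\ge\lambda_j\ \text{ for }n>N_j.
\]

\begin{Lemma}\label{L04}
Suppose that $\{\Pi_M\}$ is $l^2$-bounded on $L^p(\Sp^{d-1})$, and let $\mathcal F$ be a family of radial partial sums which is $l^2$-bounded on $L^p(\sigma)$. Then the projections $T_E$, where $E$ ranges over the lacunary sets such that $\cR_{\nu_j,N_j}\in\mathcal F$ for all $j\le M$, are $l^2$-bounded on $L^p(X)$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L04}]
We have $T_E=\sum_{j\le M}\cR_{\nu_j,N_j}P_j$, and each summand commutes with $\varphi_k$. On the range of $\varphi_k$, the $j$-th summand equals $P_j$ if $\lambda_j>2^{k+1}$, and it vanishes if $\lambda_j<2^{k-1}$. The indices of the first kind form an initial segment $j\le M_k$. Hence $\varphi_kT_E=A_{E,k}\varphi_k$, where
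\[
 A_{E,k}=\Pi_{M_k}+\sum_{j:\ 2^{k-1}\le\lambda_j\le2^{k+1}}\cR_{\nu_j,N_j}(\Pi_j-\Pi_{j-1}).
\]
By lacunarity, the sum has at most three terms. By Fubini's theorem, $\{\Pi_M\}$ and $\mathcal F$ are $l^2$-bounded on $L^p(X)$, and thus so is $\{A_{E,k}\}$. Applying Lemma~\ref{L03} twice, we obtain
\[
 \Bigl\Vert\Bigl(\sum_i|T_{E_i}f_i|^2\Bigr)^{1/2}\Bigr\Vert_p
 \le C\Bigl\Vert\Bigl(\sum_{i,k}|A_{E_i,k}\varphi_kf_i|^2\Bigr)^{1/2}\Bigr\Vert_p
 \le C\Bigl\Vert\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\Vert_p .\qedhere
\]
\end{proof}

We next need pointwise bounds for the radial functions which are uniform in $\nu$. Let either $\rho=\sin r$ and $\bar r=\pi/2$, or $\rho=r$ and $\bar r=\infty$. A dot denotes $\rho\,d/dr$. Consider the equation
\begin{equation}\label{ode}
 \ddot y+Qy=0\quad\text{on }(0,\bar r),\qquad Q=\Lambda\rho^2-\nu^2,
\end{equation}
where $\nu\ge0$ and $\Lambda>0$, with $\Lambda>\nu^2$ in the first case. A solution is \emph{regular} if $y/\rho^\nu$ extends to a smooth even function of $r$ which is positive at $0$. We set
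\[
 \cE=Qy^2+\dot y^2,\qquad \cA=\cE/\sqrt Q\quad\text{where }Q>0,
\]
and we note that $\dot\cE=\dot Qy^2\ge0$. The following is an estimate of Sonin--P\'olya type.

\begin{Lemma}\label{L05}
Let $y$ be a regular solution of \eqref{ode}, and let $\bar\cA=\lim_{r\to\bar r}\cA$. There exists $Q_1>0$ such that
\[
 y^2\le C\bar\cA\,(|Q|+Q_1)^{-1/2},\qquad
 \dot y^2\le C\bar\cA\,(Q_++Q_1)^{1/2}\qquad\text{on }(0,\bar r),
\]
where $Q_+=\max\{Q,0\}$ and $C$ is an absolute constant.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L05}]
Let $r_0\in[0,\bar r)$ be the zero of $Q$, and set $\beta=\dot Q/(2Q^{3/2})$ on $(r_0,\bar r)$. The function $\beta\sqrt Q=\rho'(1+\nu^2/Q)$ is positive and nonincreasing. It follows that $\beta$ decreases from $\infty$ to $0$. Define $r_1$ by $\beta(r_1)=1$, and let $Q_1=Q(r_1)$.

We have $\dot\cA=\beta(Qy^2-\dot y^2)=-\beta(y\dot y)^{\displaystyle\cdot}$. Thus $\widetilde\cA=\cA+\beta y\dot y$ has the derivative $\dot\beta y\dot y$. On $[r_1,\bar r)$, we have $|y\dot y|\le\cA/2\le\widetilde\cA$, and the total variation of $\beta$ is $1$. By Gr\"onwall's lemma, the limit $\bar\cA$ exists, and $\cA\le6\bar\cA$ on $[r_1,\bar r)$. Since $Q\ge Q_1$ there, both inequalities hold on this interval.

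On $(0,r_1]$, the function $\cE$ increases from $0$, so $0\le\cE\le6\bar\cA\sqrt{Q_1}$. On $(0,r_0]$, the equation shows that $y$ and $\dot y$ are positive and increasing, while $\cE\ge0$ gives $|Q|y^2\le\dot y^2$. Consequently,
\begin{equation}\label{left}
 \dot y^2\le6\bar\cA\sqrt{Q_1},\qquad |Q|y^2\le6\bar\cA\sqrt{Q_1}\qquad\text{on }(0,r_1].
\end{equation}

We claim that $|y|\le2|y(r_1)|$ on $(0,r_1]$. If $\nu=0$, let $r_*=0$. If $\nu>0$, let $r_*>r_0$ be the first zero of $\dot y$ in $(0,r_1]$; if there is none, then $y$ is increasing and the claim is clear. Set $y_*=y(r_*)>0$, so that $0<y\le y_*$ before $r_*$. After $r_*$, the function $y^2+\dot y^2/Q$ is nonincreasing, and its limit at $r_*$ is $y_*^2$. Hence $|y|\le y_*$ and $|\dot y|\le\sqrt Q\,(y_*^2-y^2)^{1/2}$. Using $\beta\sqrt Q\ge\sqrt{Q_1}$ on $(r_0,r_1]$, we get
\[
 \arccos\frac{y(r_1)}{y_*}\le\int_{r_0}^{r_1}\sqrt Q\,\frac{dr}\rho
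 =\int_0^{Q_1}\frac{dQ}{2\beta Q}\le\int_0^{Q_1}\frac{dQ}{2\sqrt{Q_1Q}}=1 .
\]
Since $\cos1>1/2$, the claim follows. It gives $Q_1y^2\le24\bar\cA\sqrt{Q_1}$ on $(0,r_1]$, which together with \eqref{left} completes the proof.
\end{proof}

\begin{Lemma}\label{L06}
Let $X=\Sp^d$, and assume \eqref{range}. The family of all $\cR_{\nu,N}$ is $l^2$-bounded on $L^p(\sigma)$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L06}]
Let $N\ge0$ and $\ell=N+\nu$. The case $\ell=0$ concerns a single bounded operator, so assume that $\ell\ge1/2$. Write $y_n=y_{\nu,n}$ and $y=y_N$, and let $D=(1-x^2)\,d/dx$. Then
\[
 Ly=\Lambda y,\qquad L=-\frac d{dx}(1-x^2)\frac d{dx}+\frac{\nu^2}{1-x^2},\qquad\Lambda=\ell(\ell+1).
\]
This is \eqref{ode} with $\rho=\sin r$, $\dot y=-Dy$, and $Q=\Lambda(x_0^2-x^2)$, where $x_0=(1-\nu^2/\Lambda)^{1/2}$.

We first bound $\bar\cA$. By Jensen's inequality,
\[
 \Lambda\ge\nu^2\int\frac{y^2}{1-x^2}\,dx\ge\nu^2\Bigl(1-\int x^2y^2\,dx\Bigr)^{-1},
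\]
whence $\int x^2y^2\,dx\le x_0^2$. As $y^2$ is even,
\[
 \cE|_{r=\pi/2}=\int_0^12\Lambda xy^2\,dx=\Lambda\int_{-1}^1|x|y^2\,dx\le\Lambda x_0,
\]
and thus $\bar\cA\le\sqrt\Lambda$. Let $\omega^2=\Lambda x_0\operatorname{dist}(x,\{\pm x_0\})+Q_1$. Then $\frac12(Q_++Q_1)\le\omega^2\le|Q|+Q_1$, so Lemma~\ref{L05} and parity give
\begin{equation}\label{pt}
 y^2\le C\sqrt\Lambda\,\omega^{-1},\qquad (Dy)^2\le C\sqrt\Lambda\,\omega\qquad\text{on }(-1,1).
\end{equation}

Next, apply $L-\Lambda$ to the recurrence $xy=a_{N+1}y_{N+1}+a_Ny_{N-1}$. Since $(L-\Lambda)(xy)=2xy-2Dy$, we obtain
\[
 xy-Dy=(\ell+1)a_{N+1}y_{N+1}-\ell a_Ny_{N-1}.
\]
Eliminating $y_{N-1}$ yields $(2\ell+1)a_{N+1}y_{N+1}=(\ell+1)xy-Dy$. We insert this in the Christoffel--Darboux formula, according to which the kernel of $K_{\nu,N}$ is
\[
 a_{N+1}\frac{y_{N+1}(x)y(x')-y(x)y_{N+1}(x')}{x-x'}.
\]
With $\vartheta=\ell/(2\ell+1)\ge1/4$, the result is
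\[
 K_{\nu,N}=\Gamma+(1-\vartheta)\,y\otimes y,\qquad
 \Gamma g=\frac{y\,\cH(g\,Dy)-Dy\,\cH(gy)}{2\ell+1}.
\]
Therefore $\Gamma=K_{\nu,N-1}+\vartheta\,y\otimes y$, which implies $\Gamma-\Gamma^2=\vartheta(1-\vartheta)\,y\otimes y$ and
\[
 K_{\nu,N}=\Gamma+\vartheta^{-1}(\Gamma-\Gamma^2).
\]
By \eqref{pt}, the inequality $\sqrt\Lambda\le2\ell+1$, and Lemma~\ref{L02}, the operators $m^{-1/2}\Gamma m^{1/2}$ are $l^2$-bounded on $L^p(\sigma)$. The last identity then gives the assertion.
\end{proof}

On the ball, it suffices to treat indices $N$ which are large in terms of $\nu$.

\begin{Lemma}\label{L07}
Let $X=\BB^d$. There exist infinite sets $\mathcal N_\nu\subset\mathbb N$ such that $\{\cR_{\nu,N}:\nu\in\frac12\mathbb N_0,\ N\in\mathcal N_\nu\}$ is $l^2$-bounded on $L^p(\sigma)$ for every $p$ satisfying \eqref{range}.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L07}]
Let $R=(N+\nu/2+1/4)\pi$. For $N$ large in terms of $\nu$, we have $z_{\nu,N}<R<z_{\nu,N+1}$. Given $r,s\in(0,1)$, we integrate
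\[
 \Phi(z)=zJ_\nu(zr)J_\nu(zs)\frac{H_\nu^{(1)}(z)}{J_\nu(z)}
\]
over the boundary of the half-strip $0<\operatorname{Re}z<R$, $\operatorname{Im}z>0$, indented above the poles. The function $\Phi$ decays exponentially in the half-strip, and it is real on the imaginary axis. On the real axis, $\operatorname{Re}\Phi=zJ_\nu(zr)J_\nu(zs)$. By the Wronskian relation, the residue at $z_{\nu,n}$ is $-(2i/\pi)y_{\nu,n}(r^2)y_{\nu,n}(s^2)$. Taking real parts and using Lommel's integral \cite[\S5.11]{W}, we obtain
\begin{equation}\label{ker}
 2\sum_{n\le N}y_{\nu,n}(r^2)y_{\nu,n}(s^2)
 =\frac{y(r)\dot y(s)-\dot y(r)y(s)}{r^2-s^2}+\operatorname{Re}\int_R^{R+i\infty}\Phi(z)\,dz,
\end{equation}
where $y(r)=J_\nu(Rr)$ and $\dot y=ry'$.

The function $y$ is a regular solution of \eqref{ode} with $\rho=r$, $\Lambda=R^2$, and $\bar\cA=2/\pi$. By Lemma~\ref{L05}, we have $y^2\le C\omega^{-1}$ and $\dot y^2\le C\omega$, where $\omega^2=R^2|x-\nu^2/R^2|+Q_1$. Thus, by Lemma~\ref{L02}, the first term in \eqref{ker} contributes an $l^2$-bounded family.

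For the second term, we use Hankel's asymptotic formulas \cite[Chapter~7]{W}. If $N$ is large in terms of $\nu$, then $|H_\nu^{(1)}(z)/J_\nu(z)|\le4e^{-2t}$ for $z=R+it$ and $t\ge0$. Also, there exists $C_\nu\ge1$ such that, for $\zeta$ in the first quadrant, $|\zeta^{1/2}J_\nu(\zeta)|e^{-\operatorname{Im}\zeta}$ is at most $C_\nu$, and is at most $1$ when $|\zeta|\ge C_\nu$. Let $\chi$ be the indicator function of $(0,C_\nu/R)$, and assume that $R\ge2C_\nu$. The second term in \eqref{ker} then contributes to $\cR_{\nu,N}$ a kernel, relative to $\sigma$, which is bounded by
\begin{equation}\label{dom}
 C(rs)^{-(d-1)/2}\Bigl(\frac1{2-r-s}+C_\nu^2\bigl(\chi(r)+\chi(s)\bigr)\Bigr).
\end{equation}
Condition \eqref{range} means that $r^{-(d-1)/2}\in L^p(\sigma)\cap L^{p'}(\sigma)$. Hence the first part of \eqref{dom} is the kernel of a fixed bounded operator, by H\"older's inequality where $\min\{r,s\}\le1/2$ and by Hilbert's inequality elsewhere. The second part has norm at most $CC_\nu^3R^{-\epsilon}$, for some $\epsilon=\epsilon(d,p)>0$. It remains to choose the sets $\mathcal N_\nu$ so sparse that $\sum_\nu\sum_{N\in\mathcal N_\nu}C_\nu^3R^{-\epsilon}<\infty$ for every $\epsilon>0$.
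\end{proof}

\begin{proof}[Proof of the first assertions in Theorems~\ref{T01} and~\ref{T02}]
We use induction on $d$. The range \eqref{range} shrinks as $d$ increases. Thus $\{\Pi_M\}$ is $l^2$-bounded on $L^p(\Sp^{d-1})$, by Lemma~\ref{L01} if $d=2$ and by the induction hypothesis if $d>2$.

Consider an initial segment of the standard basis of $\Sp^d$ in the order \eqref{order}, and let $\lambda$ be the value of $2^j\mu_{j,n}$ for its last element. The segment is a lacunary set with $\lambda_j=2^{-j}\lambda$. By Lemmas~\ref{L04} and~\ref{L06}, the partial sum projections are $l^2$-bounded. This closes the induction, and \eqref{crit} shows that we have a Schauder basis.

On $\BB^d$, we define $E_k$ by taking $M=k$ and choosing $N_k,N_{k-1},\ldots,N_1$ in this order. We take $N_j\in\mathcal N_{\nu_j}$ larger than $k$ and than the indices used in $E_{k-1}$, and, for $j<k$, so large that $\mu_{j,N_j}\ge2\mu_{j+1,N_{j+1}}$. Then $E_k$ is lacunary with $\lambda_j=\mu_{j,N_j}$, and the sets $E_k$ increase to the whole basis. The conclusion follows from Lemmas~\ref{L04} and~\ref{L07} and from \eqref{crit}.
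\end{proof}

\section{Nonexistence of convergent truncations}\label{sec5}
We begin with the sharpness of \eqref{range}. In this case, the chain consists of radial eigenfunctions.

\begin{proof}[Proof of the remaining assertions in Theorems~\ref{T01} and~\ref{T02}]
By the remark after \eqref{crit}, it is enough to consider $p=2d/(d-1)$. Let $\nu=(d-2)/2$ and $\psi(t)=t^{1/2}J_\nu(t)$.

On $\BB^d$, set $t_n=z_{\nu,n}$ and $g_n=r^{-(d-1)/2}\psi(t_nr)$. By Siegel's theorem, $J_\nu$ and $J_{\nu+l}$ have no common positive zero when $l\geq1$; cf.~\cite[\S15.28]{W}. Hence the eigenvalue of $g_n$ is simple, and every eigenbasis contains a multiple of $g_n$. On $\Sp^d$, the standard basis contains the zonal harmonics. Set $t_n=2n+(d-1)/2$. By Hilb's formula \cite[Theorem~8.21.12]{S}, a suitable multiple $g_n$ of the zonal harmonic of degree $2n$ satisfies
\[
 (\sin r)^{(d-1)/2}g_n=\psi(t_nr)+O(r),\qquad 0<r\le\pi/2,
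\]
uniformly in $n$. Moreover, $g_n$ is even about the equator.

In both cases, $\Vert g\Vert_p^p$ is a constant multiple of $\int|\rho^{(d-1)/2}g|^p\,dr/\rho$ for such radial $g$. Since $\int_1^\infty|\psi|^p\,dt/t=\infty$, we get $\Vert g_n\Vert_p\to\infty$. On the other hand, $\psi$ is uniformly H\"older continuous of order $1/2$ on $[0,\infty)$, and $t_{n+1}-t_n\le C$. Thus $|\psi(t_{n+1}r)-\psi(t_nr)|\le Cr^{1/2}$, and $\Vert g_n-g_{n+1}\Vert_p\le C$.

Now let $E$ be finite with $T_Eg_{n_0}=g_{n_0}$, and let $n\ge n_0$ be the largest index for which $T_Eg_n=g_n$. Then $T_E(g_n-g_{n+1})=g_n$, so
\[
 \Vert T_E\Vert_{L^p\to L^p}\ge\frac1C\inf_{n\ge n_0}\Vert g_n\Vert_p .
\]
Since $n_0$ is arbitrary, \eqref{crit} cannot hold.
\end{proof}

We turn to Theorem~\ref{T03}. For a bounded open set $U\subset\RR^2$, let $G_U$ be the inverse of the Dirichlet Laplacian, regarded as a compact operator on $L^2(\RR^2)$. The eigenvalues, and the spectral projections of isolated groups of them, depend continuously on $G_U$ in the operator norm. For subsets of a fixed disc, $G_U$ converges in norm in the following standard situations \cite[\S2.3]{H}: along increasing unions; under bi-Lipschitz deformations tending to the identity, uniformly in $U$; and when an opening in a straight wall shrinks to a point.

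A \emph{block} is a bounded connected open set which lies in a strip $\alpha<x_1<\alpha'$ and coincides with the strip near $(\alpha,0)$ and $(\alpha',0)$. We also require that it coincide with a half-plane near some horizontal boundary segment inside the strip. We say that $V$ is \emph{adjacent} to $U$ if the strip of $V$ begins where that of $U$ ends. From now on, eigenfunctions are real and normalized in $L^2$.

\begin{Lemma}\label{L08}
Let $V$ be a block adjacent to a block $U$. Suppose that $\lambda$ is a simple eigenvalue of both, with eigenfunctions $u$ on $U$ and $v$ on $V$. For every $\epsilon>0$, there is a block $W\supset U$ in the $\epsilon$-neighborhood of $U\cup V$ such that $\Vert G_W-G_{U\cup V}\Vert<\epsilon$ and $W$ has two simple eigenvalues within $\epsilon$ of $\lambda$, with eigenfunctions within $\epsilon$ of $(u\pm v)/\sqrt2$ in $L^2$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L08}]
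Stretch $V$ horizontally by a factor $s$, keeping its left wall fixed, and call the result $V_s$. Let $W_{s,\delta}$ be the union of $U$, $V_s$, and the segment $|x_2|<\delta$ of their common wall. The eigenvalue of $V_s$ issuing from $\lambda$ has the derivative $-2\Vert\partial_1v\Vert_2^2<0$ at $s=1$. Fix a small $\eta>0$, and then a small $\delta>0$. For $|s-1|\le\eta$, the block $W_{s,\delta}$ has exactly two eigenvalues near $\lambda$, counted with multiplicity. Their spectral projection is as close as we wish to the projection onto the span of $u$ and $v$. The eigenfunction $w_s$ of the lower eigenvalue is close to $\pm u$ at $s=1-\eta$ and to $\pm v$ at $s=1+\eta$.

If the two eigenvalues are distinct for all $s$, then $w_s$ may be chosen continuous in $s$, so $|(w_s,u)|=|(w_s,v)|$ for some $s$. Up to a sign, $w_s$ is then close to one of the functions $(u\pm v)/\sqrt2$. By orthogonality, the second eigenfunction is close to the other, and we take $W=W_{s,\delta}$.

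Otherwise, the eigenvalue is double for some $s$. Choose an orthonormal basis $w_+,w_-$ of the eigenspace close to $(u\pm v)/\sqrt2$, and let $\Sigma$ be a short horizontal boundary segment of $V_s$ as in the definition of a block. By reflection, the normal derivatives $\xi_\pm=\partial_nw_\pm$ are real-analytic on $\Sigma$. They are linearly independent by unique continuation, since $W_{s,\delta}$ is connected. A nonzero binary quadratic form is a product of two complex linear forms, so $\xi_+^2$, $\xi_+\xi_-$, and $\xi_-^2$ are linearly independent as well. Hence there is $h\in C_0^\infty(\Sigma)$ with
\[
 \int_\Sigma h\xi_\pm^2=\pm1,\qquad\int_\Sigma h\xi_+\xi_-=0 .
\]
Displace $\Sigma$ in the normal direction by $th$. By Hadamard's formula for multiple eigenvalues \cite[\S2.5]{H} and analytic perturbation theory \cite[Chapter~VII]{K}, the first-order perturbation of the eigenvalue is the matrix $-t\operatorname{diag}(1,-1)$ in the basis $w_\pm$. For small $t\neq0$, the eigenvalue therefore splits into two simple ones, with eigenfunctions close to $w_\pm$. The displaced block is the required $W$.
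\end{proof}

For $i\in\mathbb N$, we say that a pair of functions $(a,b)$ has the \emph{property $(P_i)$} if
\begin{equation}\label{Pi}
 i\,\Vert a+b\Vert_p<\Vert a+cb\Vert_p\qquad\text{for }c\in\{0,1/2\}\text{ and }1\le p\le2-1/i .
\end{equation}
This property is invariant under dilations. It is also stable under small $L^2$ perturbations supported in a fixed bounded set.

\begin{Lemma}\label{L09}
For each $i\in\mathbb N$, there exist $\kappa_i>1$, $C_i>0$, and a family $\cD_i$ of blocks with the following properties. The first two eigenvalues $\lambda_1$ and $\lambda_2$ of each member are simple, and $\lambda_2>\kappa_i\lambda_1$. Its diameter is at most $C_i\lambda_1^{-1/2}$, and the corresponding eigenfunctions, with suitable signs, have the property $(P_i)$. The ratios $\lambda_2/\lambda_1$ fill an interval of positive length.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L09}]
Let $V$ be a unit square, and let $U$ be a rectangle with sides $L\geq1$ and $(2-L^{-2})^{-1/2}$. Both have the first eigenvalue $2\pi^2$. Their positive ground states satisfy $\Vert v\Vert_p\le1$ and $\Vert u\Vert_p\ge L^{1/p-1/2}/2$ for $1\le p\le2$. Hence the pair $\bigl((v+u)/\sqrt2,(v-u)/\sqrt2\bigr)$ has the property $(P_i)$ if $L$ is large.

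We now follow the proof of Lemma~\ref{L08}. The first eigenvalue of a connected set is simple and has a positive eigenfunction, so the first alternative in that proof occurs. We obtain $s_0$ and $\delta$ such that the first two eigenfunctions of $W_{s,\delta}$ have the property $(P_i)$ for all $s$ near $s_0$. The ratio $\lambda_2/\lambda_1$ is real-analytic in $s\in[1-\eta,1+\eta]$. It is not constant if $\delta$ is small, since for $\delta=0$ it equals $1$ at $s=1$ and exceeds $1$ at $s=1+\eta$. We let $\cD_i$ consist of the blocks $W_{s,\delta}$ with $s$ in a short compact interval around $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T03}]
We construct blocks $\Omega_1\subset\Omega_2\subset\cdots$ and integers $1=i_1\le i_2\le\cdots$. Each $\Omega_k$ has a distinguished simple eigenvalue $\mu_k$, with an eigenfunction $b_k$. We start with $\Omega_1\in\cD_1$ and its second eigenvalue.

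Given $\Omega_{k-1}$, choose a dilated and translated member $V$ of $\cD_{i_k}$ which is adjacent to $\Omega_{k-1}$ and satisfies $\lambda_1(V)=\mu_{k-1}$. Since the ratios fill an interval, we may also require that $\lambda_2(V)$ not be an eigenvalue of $\Omega_{k-1}$. Let $a$ and $b$ be the first two eigenfunctions of $V$. We obtain $\Omega_k$ from Lemma~\ref{L08}, applied to $\Omega_{k-1}$ and $V$ with $\lambda=\mu_{k-1}$ and a small $\epsilon_k\le2^{-k}$. It has simple eigenvalues with eigenfunctions
\begin{equation}\label{link}
 w_k^\pm\ \text{ close to }\ (b_{k-1}\pm a)/\sqrt2 .
\end{equation}
If $\epsilon_k$ is small enough, it also has a larger simple eigenvalue $\mu_k>\kappa_{i_k}\mu_{k-1}$, with an eigenfunction $b_k$ close to $b$. Setting $a_k=(w_k^+-w_k^-)/\sqrt2$, we may then assume that $(a_k,b_k)$ has the property $(P_{i_k})$.

The integers $i_k$ are chosen as follows. We keep the value $i$ until
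\[
 C_{i+1}\mu_k^{-1/2}\bigl(1-\kappa_{i+1}^{-1/2}\bigr)^{-1}\le2^{-i},
\]
and then we pass to $i+1$. This happens after finitely many steps, because $\mu_k$ grows geometrically while $i$ is fixed. Thus $i_k\to\infty$, and the diameters of the blocks taken from $\cD_{i+1}$ add up to at most $2^{-i}$. In particular, all $\Omega_k$ lie in a disc which is determined in advance. The union $\Omega=\bigcup_k\Omega_k$ is bounded, open, and connected, and $G_{\Omega_k}\to G_\Omega$ in norm.

The blocks attached after the step $k$ have no eigenvalues below $\mu_k$, whereas the eigenvalues of $w_k^\pm$ are smaller than $\mu_k$. Therefore, at each later step $j$, these two eigenvalues, their eigenfunctions, and their distances to the rest of the spectrum change arbitrarily little if $\epsilon_j$ is small. At each step only finitely many such quantities need to be controlled. We may thus choose the $\epsilon_j$ successively so that, for every $k\geq2$, the domain $\Omega$ has two simple eigenvalues with eigenfunctions $\widehat w_k^\pm$ as close to $w_k^\pm$ as we please.

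Let
\[
 f_k=\widehat w_k^+-\widehat w_k^-+\widehat w_{k+1}^++\widehat w_{k+1}^-,
\]
which is close to $\sqrt2(a_k+b_k)$ by \eqref{link}. Fix any eigenbasis of $\Omega$. By simplicity, it contains all the $\widehat w_k^\pm$ up to unimodular factors, which we ignore. Suppose that a finite subset $E$ contains both $\widehat w_k^\pm$, but not both $\widehat w_{k+1}^\pm$. By \eqref{link}, the restriction of each $\widehat w_{k+1}^\pm$ to $\Omega_k$ is close to $b_k/\sqrt2$. Hence the restriction of $T_Ef_k$ to $\Omega_k$ is close to $\sqrt2(a_k+cb_k)$, with $c=0$ or $c=1/2$. All these errors are governed by $\epsilon_j$ with $j>k$, which are selected after $(a_k,b_k)$ is fixed. We take them so small that the strict inequality \eqref{Pi} persists. Then
\begin{equation}\label{big}
 \Vert T_Ef_k\Vert_p\ge i_k\Vert f_k\Vert_p,\qquad1\le p\le2-1/i_k .
\end{equation}

Finally, let $p<2$, and let $k_0\geq2$ be so large that $p\le2-1/i_{k_0}$. If a finite set $E$ contains both $\widehat w_{k_0}^\pm$, then there exists $k\ge k_0$ such that $E$ contains both $\widehat w_k^\pm$ but not both $\widehat w_{k+1}^\pm$. By \eqref{big}, we have $\Vert T_E\Vert_{L^p\to L^p}\ge i_{k_0}$. Since $k_0$ may be arbitrarily large, \eqref{crit} fails. The case $p>2$ follows by duality.
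\end{proof}

\end{document}
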